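\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\n}{\mathfrak n}
\newcommand{\s}{\mathfrak s}
\newcommand{\z}{\mathfrak z}
\newcommand{\m}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fe}{\mathfrak e}
\newcommand{\ii}{\mathfrak i}
\newcommand{\fj}{\mathfrak j}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fq}{\mathfrak q}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fx}{\mathfrak x}
\newcommand{\G}{\mathfrak G}
\newcommand{\F}{\mathcal F}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ver}{Ver}

\newtheorem{theorem}{Theorem}[section]
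\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\begin{document}
\title[The Kac--Weisfeiler conjecture]{The first Kac--Weisfeiler conjecture\\ and tensor categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the first Kac--Weisfeiler conjecture: for every finite dimensional
restricted Lie algebra $\g$ over an algebraically closed field of
characteristic $p$, the largest dimension of a simple module is
$p^{(\dim\g-\ind\g)/2}$. Equivalently, the centre of $U(\g)$ has the same rank
as $S(\g)^\g$, which is a numerical Duflo theorem in characteristic $p$. The
main tool is a reduction carried out in the Verlinde tensor category. For $p>3$
we also use the classification of simple Lie algebras.
\end{abstract}
\maketitle

\section{Introduction}

Andler and Sahi \cite{AS} placed the Duflo isomorphism
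$U(\g)^\g\approx S(\g)^\g$ of \cite{Du}, for quadratic Lie algebras, in the
setting of tensor categories. Their categories are $\mathbb Q$-linear. This
hypothesis provides the symmetrization map, by which every invariant polynomial
is the symbol of a central element. In characteristic $p$ there is no such map,
and it has not been known whether the two algebras even have the same size. For
a restricted Lie algebra they are finite modules over the $p$-centre and over
the algebra of $p$-th powers, respectively. The equality of their ranks amounts
to the formula
\begin{equation}\tag{KW}
M(\g)=p^{(\dim\g-\ind\g)/2}
\end{equation}
for the largest dimension of a simple $\g$-module. This formula was conjectured
by Weisfeiler and Kac in 1971 \cite{WK}.

In this paper we prove (KW) for all restricted Lie algebras and all primes
(Theorem \ref{main}). The inequality $\geq$ is due to Premet and Skryabin
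\cite{PS}, who also obtained equality when some linear form has a toral
stabilizer. Equality was known for completely solvable algebras \cite{WK}, for
solvable algebras with $p>2$ \cite{St1}, and for particular families such as
reductive algebras and the Poisson algebras \cite{Sk2}. The restricted Melikian
algebra is studied in \cite{Ma}. Martin, Stewart and Topley \cite{MST} proved
(KW) for restricted subalgebras of $\mathfrak{gl}_n$ when $p$ exceeds an
unspecified bound depending on $n$. The general case is described as open in
\cite{MP}. Without restrictedness the formula is false \cite{To}.

One classical approach looks for an isomorphism of $\g$-modules
$S(\g)\approx U(\g)$ (see \cite{Mi}, \cite{FP}). We only ask for equivariance
under a single element $w$ of the generic stabilizer, with $(\ad w)^p=0$. Such
elements already appear in the theory of support varieties \cite{Pr},
\cite{PS}. Semisimplification with respect to $w$, as in \cite{Ka}, turns
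$U(\g)$ into a Hopf algebra in the Verlinde category; its role here resembles
that of the Duflo--Serganova functor \cite{DS}. Under a parity condition on the
Jordan blocks of $w$, this reduces (KW) to a smaller Lie algebra (Section 2).
The rest of the paper produces such a $w$ in a minimal counterexample. Section
3 removes solvable ideals and current algebras, and Section 4 examines simple
ideals. The classification of simple Lie algebras enters only in Section 4.

\subsection{Lie algebras}

Throughout, $k$ is an algebraically closed field of characteristic $p>0$ and
$\g$ is a finite dimensional restricted Lie algebra over $k$, with centre $\z$.
Neither side of (KW) depends on the $p$-map. We often use Jacobson's theorem:
if $(\ad x)^p=\ad x'$ for each $x$ in a basis of a Lie algebra, then
$x\mapsto x'$ extends to a $p$-map. In particular every quotient of $\g$ admits
a $p$-map.

We write $S=S(\g)$ and $U=U(\g)$, with the usual filtration $U_j$, and $Z$ for
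the centre of $U$. The elements $\xi(x)=x^p-x^{[p]}$ generate the $p$-centre
$Z_p\subset Z$, and $\gr Z_p$ is the algebra of $p$-th powers in $S$. By
\cite{Za} the domain $U$ has rank $M(\g)^2$ over $Z$, and the simple modules
over a dense open subset of $\operatorname{Spec}Z$ have dimension $M(\g)$. Thus
$M(\g)$ is the PI degree of $U$.

For $\chi\in\g^*$ let $2d(\chi)$ be the rank of
$\omega_\chi(x,y)=\chi([x,y])$, and let $d(\g)$ be the maximum of $d(\chi)$.
Then (KW) reads $M(\g)=p^{d(\g)}$. If $\ii$ is an ideal, its orthogonal
$\n=\ii^\perp$ for $\omega_\chi$ is the stabilizer of $\chi|_\ii$. It is a
restricted subalgebra, and linear algebra gives
\begin{equation}\label{rank}
d(\chi)=\codim(\ii+\n)+d(\chi|_\ii)+d(\chi|_\n).
\end{equation}

Let $\mu(\g)$ be the sum of the dimensions of the nonabelian chief factors of
$\g$. For any chain of ideals from $0$ to $\g$, the number $\mu(\g)$ is at most
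the sum of the dimensions of the nonsolvable factors. Hence $\mu$ does not
increase on passing to subalgebras or quotients, or on extending scalars.

\begin{definition}
A Lie algebra $\g'$, over any algebraically closed field of characteristic $p$,
is \emph{smaller} than $\g$ if $(\mu(\g'),\dim\g')$ precedes
$(\mu(\g),\dim\g)$ lexicographically. A \emph{minimal counterexample} is a
restricted Lie algebra which fails \textup{(KW)}, while all smaller ones
satisfy it.
\end{definition}

\subsection{Derivations and modules}

A \emph{truncated algebra} is an algebra of the form
$k[x_1,\dots,x_m]/(x_1^p,\dots,x_m^p)$. We write $\m$ for its maximal ideal and
call the corresponding point the origin. If a Lie algebra acts on a commutative
ring by derivations, an \emph{equivariant module} is a module with an action of
the Lie algebra satisfying the Leibniz rule.

By \emph{descent} we mean the following theorem of Jacobson and Cartier (see
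\cite{Yu}). Let $A$ be a field or a truncated algebra. Let $\F\subset\Der A$ be
a free direct summand of finite rank $r$, closed under brackets and $p$-th
powers. Then $A$ is free of rank $p^r$ over $A^\F$, and $\F=\Der(A/A^\F)$.
Moreover an equivariant module, for which the action is restricted and
$A$-linear in $\F$, is generated by its invariants.

The next statement is also essentially classical (compare \cite{Bl}).

\begin{proposition}\label{free}
Let $\g$ act restrictedly by derivations on a finite dimensional commutative
local algebra $O$, with no stable ideals other than $0$ and $O$. Then $O$ is a
truncated algebra. If $\g$ also acts by derivations on a field $F\supset k$,
then every finitely generated equivariant $O\otimes F$-module is free. In
particular its stable submodules are direct summands.
\end{proposition}

\begin{proof}
Let $\g_0$ be the stabilizer of $\m$. Evaluation gives an equivariant map from
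$O$ to the restricted coinduced algebra $\Hom_{u(\g_0)}(u(\g),k)$, which is
truncated. The map is injective because its kernel is stable. It is surjective
because $\g/\g_0$ injects into $(\m/\m^2)^*$. Thus $O$ is truncated and $\g$
spans its tangent space. Any element of $O\otimes F$ of $\m$-adic order $j>0$
is therefore sent by some element of $\g$ to an element of order $j-1$. So
$O\otimes F$ has no proper nonzero stable ideal. Finally, the coefficients of
the relations in a minimal presentation of an equivariant module generate a
proper stable ideal.
\end{proof}

\section{Cohomology}

\subsection{Symbol cocycles}

Let $K$ be the fraction field of $S$, with separable and algebraic closures
$K^s\subset\bar K$. Let $\eta\in\g^*\otimes K$ be the generic point and
$\h\subset\g\otimes K$ its stabilizer. The $K$-span $\F$ of $\g$ in $\Der K$ is
$(\g\otimes K)/\h$. It has rank $2d(\g)$ and is closed under brackets and
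$p$-th powers. Its annihilator in $\Omega^1_K=\g\otimes K$ is again $\h$. By
descent, $[K:K^\g]=p^{2d(\g)}$ and $\h$ is spanned by differentials $df$ of
invariants. Multiplying by $p$-th powers and taking components, we may take
these invariants to be homogeneous polynomials. Since $df(\chi)$ is fixed by
the stabilizer of $\chi$, the algebra $\h$ is abelian.

\begin{definition}
Suppose $u\in U$ satisfies $[\g,u]\subset U_j$. Let $c(x)\in S^j(\g)$ be the
class of $[x,u]$. We call $c$ a \emph{symbol cocycle}, and extend it
$K$-linearly to $\g\otimes K$.
\end{definition}

Such a $c$ is a $1$-cocycle, and it is restricted:
$c(x^{[p]})=x^{p-1}\cdot c(x)$.

\begin{proposition}\label{symbol}
One has $M(\g)\geq p^{d(\g)}$, and the following are equivalent.
\begin{enumerate}
\item $\g$ satisfies \textup{(KW)}.
\item $\gr Z$ and $S^\g$ have the same rank over $\gr Z_p$.
\item $c(df)=0$ for every symbol cocycle $c$ and every $f\in S^\g$.
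\end{enumerate}
\end{proposition}

\begin{proof}
The ranks of $\gr Z\subset S^\g$ are $p^{\dim\g}/M(\g)^2$ and
$p^{\dim\g-2d(\g)}$. This gives the inequality and the equivalence of (1) and
(2). Let $\delta:U\to\Hom(\g,U)$ and $\delta_0:S\to\Hom(\g,S)$ be the
coboundary maps. Then (2) says that $\im\delta_0\subset\gr(\im\delta)$ have the
same rank, that is, that every symbol cocycle becomes a coboundary over $K$.
Coboundaries vanish on $\h$. Conversely, if $c$ vanishes on $\h$, the formula
$x(a,b)=(xa+c(x)b,xb)$ defines a restricted action of $\F$ on $K^2$. By descent
there is an invariant of the form $(a,1)$, so $c$ is a coboundary.
\end{proof}

\subsection{Symmetric powers}

Fix $w\in\g$ with $(\ad w)^p=0$. Then $\g$, $S$ and $U$ are modules over
$k[w]/(w^p)$, and ``free'' will refer to this ring. Write $\g$ as a direct sum
of Jordan blocks $J$, with generators $e_J$. The first part of the next
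proposition is the infinitesimal form of a computation of Almkvist and Fossum
\cite{AF}.

\begin{proposition}\label{split}
\begin{enumerate}
\item $S(J)=k[e_J^p]\otimes Q_J$, where $Q_J$ is a graded submodule which equals
$S^m(J)$ in degrees $m<p$ and is free in degrees $m\geq p$.
\item There is a $w$-equivariant filtered linear isomorphism $S\to U$ inducing
the identity on $\gr$. Consequently, if $[w,u]\in U_j$, then $[w,u]=[w,v]$ for
some $v\in U_j$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $J_n$ be the block of size $n\leq p$, with generator $e$. For $n\geq2$,
multiplication by a vector of the socle gives exact sequences
\[
0\to S^{m-1}(J_n)\to S^m(J_n)\to S^m(J_{n-1})\to0,
\]
and the same sequences for the components $Q^m_n$ of $S(J_n)/(e^p)$. For
$0<m<p$ the module $S^m(J_p)$ is a summand of $J_p^{\otimes m}$, hence free.
By descending induction on $n$, the module $S^m(J_n)$ is free for $p-n<m<p$.
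Thus $Q_n^{p-1}$ is free for $n\geq2$. Since $Q_1^m=0$ for $m\geq p$, induction
on $n$ and $m$ shows that $Q^m_n$ is free for all $m\geq p$. This proves (1).

Now lift $S(J)$ equivariantly to $U$: use symmetrization in degrees $m<p$,
projectivity for the free components of $Q_J$, and $\xi(e_J)$ for $e_J^p$. The
product of these lifts, taken in a fixed order, is the required isomorphism.
\end{proof}

Put $\bar\h=(\h\otimes_K\bar K)/(\z\otimes\bar K)$. Its $p$-map is semilinear.

\begin{corollary}\label{codim}
If the sum of the kernel and the image of the $p$-map has codimension at most
$1$ in $\bar\h$, then $\g$ satisfies \textup{(KW)}.
\end{corollary}

\begin{proof}
Work over $\bar K$, and let $c$ be a symbol cocycle. If $y$ fixes $\eta$, then
$c(y^{[p]})=y^{p-1}c(y)$ vanishes at $\eta$. If also $y^{[p]}$ is central, then
$c(y)\in y\cdot S$ by Proposition \ref{split}, so $c(y)$ vanishes at $\eta$.
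Thus the restrictions of all symbol cocycles to $\h$ span a space of dimension
at most $1$.

Define the \emph{gap} of $u\in U$ as $\deg u-\max_x\deg[x,u]$. Suppose (KW)
fails. Choose $u$ with least gap $\gamma$ among the elements whose symbol
cocycle $c$ is nonzero on $\h$. Then $\gamma\geq1$, so the symbol $f$ of $u$ is
invariant. Choose $u_1,\dots,u_r\in U$ with invariant symbols $f_i$ such that
the $df_i$ form a basis of $\h$. If $u_i$ has gap less than $\gamma$, its symbol
cocycle is $a^{-p}\delta_0b$, with $a,b$ homogeneous polynomials. Replace $u_i$
by $\tilde au_i-\tilde b$, where $\tilde a\in Z_p$ and $\tilde b\in U$ have
symbols $a^p$ and $b$. This multiplies $f_i$ by $a^p$ and increases the gap. So
we may assume that all the gaps are at least $\gamma$.

Let $c_i$ be the symbol cocycle of $u_i$ in degree $\deg u_i-\gamma$. The class
of $[u_i,u_l]$ in degree $\deg u_i+\deg u_l-\gamma-1$ is $c_l(df_i)$. This
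matrix is alternating and has rank at most $1$, so it is zero. The same
computation for $[u_i,u]$ gives $c(df_i)=-c_i(df)=0$, a contradiction.
\end{proof}

\subsection{The Verlinde category}

Finite dimensional $k[w]/(w^p)$-modules, with $w$ primitive, form a symmetric
tensor category. Its quotient by the negligible morphisms is the Verlinde
category $\Ver_p$ (see \cite{Os}, \cite{Ka}). We recall its properties. The
category $\Ver_p$ is semisimple, and the quotient functor $\Phi$ is $k$-linear
and symmetric monoidal. The simple objects are $L_a=\Phi(J_a)$ for $1\leq a<p$,
while $\Phi(J_p)=0$ and
\[
\Hom(L_1,\Phi(V))=V^w/(V^w\cap wV).
\]
For odd $p$ one has $L_2\otimes L_a=L_{a-1}\oplus L_{a+1}$, with $L_0=L_p=0$.
So the identity functor has a tensor automorphism $\sigma$ which acts on $L_a$
by $(-1)^{a-1}$. We extend $\Phi$ to infinite direct sums, and identify sums of
copies of $L_1$ with vector spaces.

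\begin{theorem}\label{reduction}
Let $w\in\g$ satisfy $(\ad w)^p=0$, and assume that each Jordan block of
$\ad w$ has size $1$, size $p$, or even size. Assume that
$\g_0=\g^w/(\g^w\cap[w,\g])$ satisfies \textup{(KW)}. Then for every symbol
cocycle $c$ and every $f\in S^\g$, the polynomial $c(df)$ vanishes at all
$\chi\in\g^*$ fixed by $w$.
\end{theorem}

\begin{proof}
By Proposition \ref{split}, $H=\Phi(U)$ is a filtered Hopf algebra with
\[
\gr H=\Phi(S)=C\otimes S(\g_0)\otimes S(N).
\]
Here $N$ is spanned by the $e_J^p$ for the blocks of size at least $2$, and $C$
is the tensor product of the objects $\bigoplus_{m<p}\Phi(S^m(J))$ for the
blocks of even size less than $p$. The algebra $\g_0$ and the corresponding
central primitive elements $\xi(e_J)$ generate a Hopf subalgebra
$H_0=U(\g_0)\otimes S(N)$ of $H$, on which $\sigma$ is trivial. The Lie algebra
$\g^w$ acts on $H$ by Hopf derivations, and preserves $H_0$.

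We construct a $\g^w$-equivariant filtered projection $H\to H_0$ whose
associated graded map is given by the augmentation of $C$. For $p=2$ we have
$H=H_0$. For odd $p$ we imitate the Cartan embedding
$g\mapsto g\,\sigma(g)^{-1}$ of a symmetric space. Let $\iota$ be the antipode
and $\epsilon$ the counit, and let $q:H\to H$ be the convolution product of the
identity and $\sigma\iota$. Then $q$ is filtered, commutes with $\g^w$, and
satisfies $q(hb)=\epsilon(b)q(h)$ for $b\in H_0$. Since $\gr H$ is commutative,
$\gr q$ is an algebra endomorphism. It acts by $2$ on $\Phi(J)$ for $J$ of even
size. For $m<p$ the object $\Phi(S^m(J))$ is a quotient of
$\Phi(J)^{\otimes m}$, so $\gr q$ acts by $2^m$ on the part of $C$ of any
degree $m$.

Choose a filtered lift $\tilde C\subset H$ of $C$. Then $H=\tilde CH_0$, so
$q(H)=q(\tilde C)$, and this is again a filtered lift of $C$. Hence the
multiplication $q(H)\otimes H_0\to H$ is a filtered $\g^w$-equivariant
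isomorphism, and $\epsilon\otimes1$ is the desired projection.

An element of $U^w$ defines a morphism $L_1\to H$. We therefore obtain
$\g^w$-equivariant maps
\[
r:U^w\to U(\g_0)\otimes S(N),\qquad \bar r:S^w\to S(\g_0)\otimes S(N),
\]
compatible with filtrations and symbols; here $N$ has degree $p$. A form $\chi$
fixed by $w$ gives an algebra morphism $\Phi(S)\to L_1$, which kills $\Phi(J)$
for $J$ of even size. Thus $a(\chi)$, for $a\in S^w$, is the value of
$\bar r(a)$ at the point $\chi_0$ given by $\chi$ on $\g_0$ and by
$\chi(e_J)^p$ on $N$.

Let $c$ come from $u\in U$. By Proposition \ref{split} we may assume
$[w,u]=0$, at the cost of changing $c$ by a coboundary; this does not affect
$c(df)$. Expanding $r(u)$ in the monomials of $S(N)$, we see that
$\bar r\circ c$ induces on $\g_0$ an $S(N)$-linear combination $c_0$ of symbol
cocycles of $\g_0$. Likewise $f_0=\bar r(f)$ is an $S(N)$-linear combination of
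invariants. By Proposition \ref{symbol}, $c_0(df_0)=0$, the differential being
taken along $\g_0^*$. Finally $df(\chi)$ lies in $\g^w$. Its image in $\g_0$ is
$df_0(\chi_0)$, because $(\g^*)^w\to\g_0^*$ is surjective and $p$-th powers have
zero differential. So $c(df)(\chi)=c_0(df_0)(\chi_0)=0$.
\end{proof}

\begin{corollary}\label{odd}
Let $\g$ be a minimal counterexample. Then $p\geq5$. Every nonzero $w\in\bar\h$
with $w^{[p]}=0$ has a Jordan block on $\g\otimes\bar K$ whose size is odd and
lies between $3$ and $p-2$.
\end{corollary}

\begin{proof}
By Proposition \ref{symbol}, some $c(df)$ is nonzero at $\eta$. For $w$ as in
the statement, $\g_0$ admits a $p$-map and is smaller than $\g$. So Theorem
\ref{reduction}, applied over $\bar K$, forces a block of the stated size. Such
a $w$ exists by Corollary \ref{codim}, whence $p\geq5$.
\end{proof}

\section{Mackey theory}

From now on $p\geq5$.

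\subsection{Solvable ideals}

We begin with the usual reduction along abelian and Heisenberg ideals (compare
\cite[Ch.~10]{Di}, \cite{WK}, \cite{St1}). Let $\fa$ be an ideal such that
$[\fa,\fa]$ is central in $\g$ and has dimension at most $1$, and let $V$ be a
simple $\g$-module. For $u\in\fa$ we have $(\ad u)^3=0$. Hence $u^p$ acts on
$V$ by $\lambda(u)^p$, for a linear form $\lambda\in\fa^*$. Let $\n$ be the
stabilizer of $\lambda$, and put $\n'=\n/(\n\cap\ker\lambda)$.

\begin{proposition}\label{heis}
If $\n'$ satisfies \textup{(KW)}, then $\dim V\leq p^{d(\chi)}$ for some
$\chi\in\g^*$ which extends $\lambda$.
\end{proposition}

\begin{proof}
The space $V^\lambda$ on which $\fa\cap\n$ acts by $\lambda$ is nonzero and
stable under $\fa+\n$. The symplectic space $\ker\lambda/(\n\cap\ker\lambda)$
generates on $V^\lambda$ a Weyl algebra modulo $p$-th powers, that is, a matrix
algebra of size $p^{d(\lambda)}$. The action of $\n$ on this algebra is given
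by symmetrized quadratic elements. Subtracting them, we get
$V^\lambda=V_1\otimes V_2$, where $\dim V_1=p^{d(\lambda)}$ and $V_2$ is an
$\n'$-module. If $V_2'\subset V_2$ is simple, then $V_1\otimes V_2'$ is stable
under $\fa+\n$ and generates $V$. Since $Z_p$ acts by scalars,
\[
\dim V\leq p^{\codim(\fa+\n)+d(\lambda)+d(\n')}.
\]
The image of $\fa\cap\n$ in $\n'$ is zero, or a line on which $\lambda\neq0$.
By scaling, some extension $\chi$ of $\lambda$ has $d(\chi|_\n)=d(\n')$. Now
use \eqref{rank}.
\end{proof}

\begin{corollary}\label{radical}
In a minimal counterexample, $\dim\z\leq1$ and $\bar\g=\g/\z$ is semisimple.
\end{corollary}

\begin{proof}
Take $V$ of dimension $M(\g)$. For any $\fa$ as above, $\n'$ cannot be smaller
than $\g$, so $\fa$ is central of dimension at most $1$. Apply this first to
$\z$, and then to the inverse image of an abelian ideal of $\bar\g$.
\end{proof}

\subsection{Quantizations}

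Let $\Omega$ be an algebraic closure of $k((\hbar))$, and let $R\subset\Omega$
be its valuation ring, with maximal ideal $\m_R$.

\begin{definition}
A \emph{quantization} of $\chi\in\g^*$ is a nonzero free $R$-module of finite
rank, with operators $\rho(x)$ linear in $x\in\g$, such that
$[\rho(x),\rho(y)]=\hbar\rho([x,y])$ and each $\rho(x)-\chi(x)$ is nilpotent
modulo $\m_R$.
\end{definition}

Then $\rho/\hbar$ is a representation of $\g$ over $\Omega$. An element of $U$
whose symbol is nonzero at $\chi$ acts invertibly in it. So if the forms in a
dense subset of $\g^*$ have quantizations of rank at most $n$, then $U$ embeds
in a product of matrix algebras of size at most $n$, and $M(\g)\leq n$.

The next proposition says that the Moyal product quantizes an orbit without
corrections, provided that the filtration is long enough. Let $\fj$ be a
restricted ideal of $\g$, with a filtration
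$\fj=\fj_0\supset\dots\supset\fj_{s+1}=0$ such that
\[
s\geq3,\qquad [\fj_i,\fj_l]\subset\fj_{i+l},\qquad [\g,\fj_l]\subset\fj_{l-1}.
\]
Let $\chi\in\g^*$, $\n=\fj^\perp$ and $d=d(\chi|_\fj)$. We call $\chi$
\emph{adapted} if there are integers $0\leq\nu_a\leq s$ and elements
$u_a\in\fj_{s-\nu_a}$, for $1\leq a\leq 2d$, with the following property. The
matrix $P_{ab}=\chi([u_a,u_b])$ is invertible after its entries with
$\nu_a+\nu_b\neq s$ are replaced by zero.

\begin{proposition}\label{moyal}
If $\chi$ is adapted, the form $(\chi|_\fj,0)$ on $\fj\rtimes\n$ has a
quantization $\rho$ of rank $p^d$ such that
\begin{enumerate}
\item $\rho(u,-u)=\chi(u)$ for $u\in\fj\cap\n$;
\item $\rho(u,D)^p=\chi(u)^p$ whenever $[u+D,\fj_l]\subset\fj_{l+s-1}$ for all
$l$.
\end{enumerate}
\end{proposition}

\begin{proof}
The stabilizer $\G_0$ of $(\chi|_\fj,0)$ in the restricted algebra
$\G=\fj\rtimes\n$ has codimension $2d$. Evaluation at this form gives an
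equivariant map from $S(\G)$ to the truncated algebra
$A=\Hom_{u(\G_0)}(u(\G),k)$. Write $H_x$ for the image of $x\in\G$. The
functions $v_a=H_{u_a}-\chi(u_a)$ are coordinates on $A$. So $A$ is a Poisson
quotient of $S(\G)$, with a symplectic form $\omega$, and $x$ acts on $A$ with
Hamiltonian $H_x$.

Filter the algebra $A$ by giving $H_u$ weight at most $s-l$ for $u\in\fj_l$.
The bracket lowers weights by at least $s$. As $\chi$ is adapted, the matrix
$\{v_a,v_b\}$ is invertible in $\gr A$, where $v_a$ is placed in degree
$\nu_a$. So $\gr A$ has derivations dual to the $v_a$, and the $p^{2d}$
truncated monomials in the $v_a$ form a basis of $\gr A$. In other words, the
filtration is the monomial one in which $v_a$ has weight $\nu_a$. Give $dv_a$
the same weight. Inverting the matrix, we see that $\omega$ has weight at most
$s$.

The form $\omega$ is exact. Indeed, for a vector field $X$ the operator
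$i_{X^p}-L_X^{p-1}i_X$ corresponds under the Cartier isomorphism to contraction
with the Frobenius twist of $X$ \cite[\S2]{BK}. If $X$ comes from $\G$, then $X$
and $X^p$ are Hamiltonian, so this operator sends $\omega$ to an exact form.
These $X$ span the tangent space, so the Cartier image of $\omega$ is zero.

Next we make $\omega$ constant by a filtered change of coordinates. Let
$\omega_0$ be its constant part. The first nonconstant term of $\omega$, by
polynomial degree, is $d\theta$ with $\theta$ homogeneous and of weight at most
$s$. Solve $i_Y\omega_0=\theta$. Since $P_{ab}=0$ for $\nu_a+\nu_b<s$, the
function $Y(v_a)$ has weight at most $\nu_a$, and it lies in $\m^2$. The
substitution $v_a\mapsto v_a-Y(v_a)$ is a filtered automorphism which removes
the term in question. After finitely many steps $\{v_a,v_b\}=P_{ab}$.

The Moyal product for $P$ is defined over $\mathbb Z[1/2]$, and passes to
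$A[\hbar]$. It gives a Weyl algebra modulo $p$-th powers, which has a
Schr\"odinger module of rank $p^d$. The term of order $\hbar^j$ in the product
lowers weights by at least $js$, and only odd $j$ occur in commutators. An
element $x\in\G$ raises weights by at most $1$, so $dH_x$ and $H_x$ have weight
at most $s+1$. Since $2(s+1)<3s$, the Moyal commutator of $H_x$ and $H_y$ is
exactly $\hbar H_{[x,y]}$. This defines $\rho$.

In (1) the element acts trivially on $\fj$, so its Hamiltonian is constant. In
(2) the Hamiltonian has weight at most $1$. Its Moyal powers are then its
ordinary powers.
\end{proof}

\subsection{Current algebras}

Let $\g$ be a minimal counterexample. Let $\ii$ be a minimal ideal of $\bar\g$,
and $\hat\ii$ its inverse image in $\g$. By Block's theorem \cite{Bl},
$\ii=\s\otimes O$ with $\s$ simple and $O$ a truncated algebra. The algebra $O$
is the centroid of $\ii$, and $\g$ acts on it without proper nonzero stable
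ideals. Fix a form $\chi$ which is injective on $\z$, and put
\[
\kappa_b(u,v)=\omega_\chi(bu,v)-\omega_\chi(u,bv)\qquad(b\in O,\ u,v\in\ii).
\]
This depends only on $\chi|_\z$, so the map $b\mapsto\kappa_b$ is
$\g$-equivariant. The cocycle identities for the triples $(bx,y,z)$ and
$(x,y,bz)$ show that the symmetric form $\kappa_b$ is invariant. As $\ii$ is
perfect, $O$ is self-adjoint for every invariant form, and $b\mapsto\kappa_b$
is a derivation. Its kernel $B$ is a $\g$-stable subalgebra of $O$.

The next two propositions show that $O=k$. The first uses the Sugawara and
coset constructions (see \cite{GKO}).

\begin{proposition}\label{sugawara}
If $B=k$, then $O=k$.
\end{proposition}

\begin{proof}
Suppose $B=k\neq O$. Then $\z\neq0$, and $\s$ has a nondegenerate symmetric
invariant form. Choose a simple module $V$ of dimension $M(\g)$ and an element
$z\in\z$ which acts on it by $1$. We take $\chi(z)=1$. Fix a nondegenerate
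invariant form $(\ ,\ )$ on $\ii$. Then $\omega_\chi(u,v)=(\tilde Xu,v)$ for a
derivation $\tilde X$ of $\ii$, and $\kappa_b(u,v)=(X(b)u,v)$, where $X$ is the
derivation of $O$ induced by $\tilde X$. Thus $O^X=k$, and $\g$ normalizes
$OX$.

The $O$-span of $X,X^p,\dots,X^{p^{j-1}}$ is $\g$-stable, hence a direct
summand of $\Der O$. For the first $j$ at which it contains $X^{p^j}$, it is
free on these elements and closed under brackets and $p$-th powers. By descent
it is all of $\Der O$. If $\sum a_iX^{p^i}$ normalizes $OX$, then $X(a_i)=0$
for $i\geq1$. So the image of $\g$ in $\Der O$ lies in the $p$-closure of $OX$.

Let $\fq$ consist of the elements $t$ of degree at most $2$ in
$S(\hat\ii)/(z-1)$ with $\{t,\hat\ii\}\subset\hat\ii$. It is a Lie algebra which
contains $\hat\ii$, and $\g$ acts on it. The condition on $t$ says that its
quadratic part is $\ii$-invariant. This part is therefore
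$\frac12\sum(ae_i)e^i$, for dual bases $e_i,e^i$ and an arbitrary $a\in O$, and
$t$ acts on $O$ by $-aX$. Hence $\fq/\hat\ii$ maps isomorphically onto $OX$.

Let $\g+\fq$ be the quotient of $\g\ltimes\fq$ which identifies the two copies
of $\hat\ii$. Symmetrization in degree $2$ commutes with derivations, so it
extends $V$ to a module over $\g+\fq$. Let $\G$ be the $p$-closure of $\g+\fq$
in the sum of $V$ and a faithful finite dimensional module. Write $\fq_p$ and
$\hat\ii_p$ for $p$-closures in $\G$, and let $\g'$ be the kernel of the action
of $\G$ on $O$. Then
\[
\G=\g'+\fq_p,\qquad \g'\cap\fq=\hat\ii.
\]
As $\fq_p$ acts on $V$ through $U(\hat\ii)$, the module $V$ is simple over
$\g'$. Now $\g'$ preserves the nilpotent ideal $\s\otimes\m$ of $\ii$. Also
$\g'/\hat\ii$ embeds in $\G/\fq$, in which the ideals of $\g/\hat\ii$ remain
ideals and the quotient by $\g/\hat\ii$ is abelian. So
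$\mu(\g')\leq\dim\s+\mu(\g/\hat\ii)<\mu(\g)$, and $M(\g)\leq p^{d(\g')}$.

It remains to see that $d(\g')\leq d(\g)$. Take a form $\psi$ of maximal rank
on $\g'$ with $\psi(z)=1$. Extend it to $\G$ in such a way that $\psi(t)$, for
$t\in\fq$, is the value of the polynomial $t$ at $\psi|_{\hat\ii}$. By the chain
rule, $t$ minus its differential at this point lies in the stabilizer
$\G_\psi$. So the restricted subalgebra $\hat\ii_p+\G_\psi$ contains $\fq$,
hence $\fq_p$. The $p$-closure of $\g$ in $\G$ differs from $\g$ only by
central elements. Therefore $\G=\g+\G_\psi$, and
$d(\g')\leq d(\psi)=d(\psi|_\g)\leq d(\g)$. This contradicts the choice of
$\g$.
\end{proof}

\begin{proposition}\label{local}
One has $B=k$.
\end{proposition}

\begin{proof}
Suppose not. A proper stable ideal of $B$ generates one in $O$. So Proposition
\ref{free} applies to $B$, which is a truncated algebra in $m\geq1$ variables
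$x_i$. In this proof $\m$ is its maximal ideal and $s=m(p-1)\geq4$. We want to
apply Proposition \ref{moyal} to the $\m$-adic filtration. The $p$-closure of
$\ii$ need not be a $B$-module, so we first enlarge $\g$.

\smallskip
\emph{Step 1: the enlargement.} Let $\tilde\ii$ be the space of linear maps
$\phi:B\to\hat\ii$ with $\phi(b)\equiv b\phi(1)$ modulo $\z$. By the definition
of $B$, the formulas
\[
(b\phi)(b')=\phi(bb'),\qquad
[\phi,\phi'](b)=[\phi(b),\phi'(1)]=[\phi(1),\phi'(b)]
\]
make $\tilde\ii$ a Lie algebra over $B$. It is $\g$-equivariant, hence free
over $B$, and $\phi\mapsto\phi(1)$ maps it onto $\hat\ii$. Let $\phi_i$ be a
$B$-basis. The $B$-span of the $\phi_i^{p^j}$ in the enveloping algebra of
$\tilde\ii$ over $B$ is a $\g$-stable Lie algebra, closed under $p$-th powers.
Choose monic $p$-polynomials $\pi_i$ over $k$, of degree greater than $1$, such
that $\pi_i(\ad\phi_i)=0$ on $\g\ltimes\tilde\ii$. The elements $\pi_i(\phi_i)$
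are central and $\g$-invariant. Dividing by their $B$-span, we get a finite
dimensional equivariant Lie algebra $\fl\supset\tilde\ii$ over $B$, which admits
a $p$-map. The quotient $E=\fl/\tilde\ii$ is abelian.

Let $\g'$ be the quotient of $\g\ltimes\fl$ which identifies $\phi\in\tilde\ii$
with $\phi(1)\in\g$. It contains $\g$, and $\g'/\hat\ii=(\g/\hat\ii)\ltimes E$.
So $\g'$ acts on $E$ by affine vector fields, and $\g$ is the stabilizer of
$0$. Let $\fa$ be the space of affine functions on $E$, with constant function
$\mathbf 1$, and put $\g''=\g'\ltimes\fa$. By Jacobson's theorem $\g''$ has a
$p$-map which vanishes on $\fa$: for $u=b\phi_i^{p^j}$, the derivation
$(\ad u)^p$ is given by $b^p\phi_i(1)^{[p]^{j+1}}\in\g$.

We shall need the following remark. \emph{If $v\in\m^2E\otimes\m_R$, then an
automorphism of $\g'\otimes R$, congruent to the identity modulo $\m_R$, maps
$\g\otimes R$ onto the stabilizer of $v$.} To see this, let $b$ be a product of
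two elements of $\m$, let $u\in\fl\otimes\m_R$, and put $\partial=\ad(bu)$ on
$(\g\ltimes\fl)\otimes R$. For $D\in\g$ we have $b^p=b^{p-1}D(b)=0$. Also
$\partial^i\fl\subset b^i\fl$, $\partial D=-D(b)u-bD(u)$, and
$\partial^iD\in b^i\fl$ for $i\geq2$. Hence $[\partial^ix,\partial^jy]=0$ for
$i+j\geq p$, and the truncated exponential of $\partial$ is an automorphism. It
descends to $\g'$, and modulo $\hat\ii$ it is conjugation by the translation
$bu$. A product of such automorphisms proves the remark.

\smallskip
\emph{Step 2: the filtration.} Let $\fj$ be the $p$-closure in $\g''$ of the sum
of $k\mathbf 1$ and the image of $\fl$. It is an ideal. Since $\fl$ admits a
$p$-map, $\fj$ is the sum of its own centre and the image of $\fl$. For
$1\leq l\leq s$ let $\fj_l$ be the sum of $k\mathbf 1$ and the image of
$\m^l\fl$. This filtration has the properties required before Proposition
\ref{moyal}.

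Let $\chi$ now be a form on $\g''$ which is evaluation at $0$ on $\fa$, and is
general on $\g'$. By \eqref{rank} for the ideal $\fa$,
\begin{equation}\label{max}
d(\chi)=\dim E+d(\g),
\end{equation}
and this is the maximum among the forms with the same restriction to $\fa$.

The map $\omega_\chi:\fl\to\fl^*$ is $B$-linear. Proposition \ref{free}, with
$F$ the function field of $(\g')^*$, shows that its cokernel is free for
general $\chi$. So its kernel has a free complement, with basis $\psi_i$ say.
Then $\omega_\chi(b\psi_i,\psi_l)$ is the coefficient of the top monomial in
$bg_{il}$, for an invertible matrix $(g_{il})$ over $B$. The elements
$x^\alpha\psi_i\in\fj_{|\alpha|}$ show that $\chi$ is adapted. Put
$\n=\fj^\perp$, and let $\rho_1$ be the quantization given by Proposition
\ref{moyal}.

\smallskip
\emph{Step 3: a quantization of $\chi$.} Put $\n'=\n/(\n\cap\fj\cap\ker\chi)$.
It is an extension of a subalgebra of $\g''/\fj$ by the central line
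$k\mathbf 1$, so $\mu(\n')\leq\mu(\g/\hat\ii)<\mu(\g)$. The image $\fb$ of
$\n\cap(\fj+\fa)$ in $\n'$ is an ideal with $[\fb,\fb]\subset k\mathbf 1$.
Choose a $p$-map on $\n'$ which vanishes on $\fb$, and a simple $\n'$-module
over $\Omega$ on which $\xi(x)$ acts by $(\chi(x)/\hbar)^p$. The operators
$\hbar x$ generate a finite $R$-algebra, so they preserve a lattice. We obtain
a quantization $\rho_2$ of $\chi|_\n$, with $\rho_2(\mathbf 1)=1$ and
$\rho_2(D)^p=\chi(D)^p$ for $D\in\fb$.

Any form on $\n$ which agrees with $\chi$ on $\n\cap(\fj+\fa)$ extends to a
form on $\g''$ which agrees with $\chi$ on $\fj+\fa$. By \eqref{rank} and the
maximality in \eqref{max}, its rank is at most that of $\chi|_\n$. So
Proposition \ref{heis}, applied to $\fb\subset\n'$, shows that $\rho_2$ has rank
at most $p^{d(\chi|_\n)}$.

By Proposition \ref{moyal}(1), the formula
$\rho(u+D)=\rho_1(u,D)\otimes1+1\otimes\rho_2(D)$ defines a quantization of
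$\chi$ on $\fj+\n$. Let $\fe\subset\fa$ be the space of affine functions which
are constant along $\m^2E$. If $a=u+D$ lies in $\fe$, then Proposition
\ref{moyal}(2) applies to it, and the image of $D$ lies in $\fb$. Thus
\begin{equation}\label{exact}
\rho(a)^p=\chi(a)^p.
\end{equation}
Choose a basis $y_i$ of a complement to $\fj+\n$ in $\g''$, containing as many
elements of $\fe$ as possible. Induce $\rho$ to $\g''$, and impose the central
relations $\rho(y_i)^p-\hbar^{p-1}\rho(y_i^{[p]})=\chi(y_i)^p$. By the PBW
theorem and \eqref{rank}, the result is a quantization $V$ of $\chi$ of rank at
most $p^{d(\chi)}$. As $a^p$ is central and additive in $a\in\fa$, the equality
\eqref{exact} holds on $V$ for all $a\in\fe$.

\smallskip
\emph{Step 4: return to $\g$.} Take a nonzero joint eigenspace $V'$ of
$\rho(\fa)$ in $V\otimes_R\Omega$. By \eqref{exact}, the eigenvalue is
evaluation at a point $v\in\m^2E\otimes\m_R$. Lift a basis of $E$ to $\fl$, and
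apply to $V'$ the ordered monomials in these lifts with exponents less than
$p$. The commutation relations with $\fa$ show that this gives $p^{\dim E}$
independent copies of $V'$. So $\dim V'\leq p^{d(\g)}$ by \eqref{max}. The
lattice $V'\cap V$ is a direct summand of $V$, and it is preserved by the
stabilizer of $v$. By the remark in Step 1 it gives a quantization of
$\chi|_\g$. These forms are dense in $\g^*$, so $M(\g)\leq p^{d(\g)}$, a
contradiction.
\end{proof}

\section{Simple ideals}

Let $\g$ still be a minimal counterexample. By Section 3 the minimal ideals
$\s_i$ of $\bar\g$ are simple, so
\begin{equation}\label{socle}
\bigoplus\s_i\subset\bar\g\subset\bigoplus\Der\s_i.
\end{equation}
By the Block--Wilson--Strade--Premet classification \cite{PSt}, a simple Lie
algebra in characteristic $p\geq5$ is classical, of Cartan type, or (for $p=5$)
a Melikian algebra. Our reference for these algebras is \cite{St2}.

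\subsection{Classical and Melikian algebras}

Let $\s=\s_i$ be classical or Melikian. Then $\s$ has a nondegenerate symmetric
form which is invariant under $\Der\s$. So $\omega_\chi(u,v)=(Xu,v)$ on $\s$,
for some $X\in\Der\s$. When $\chi$ varies with $\chi|_\z$ fixed, $X$ runs
through a coset of $\s$. The image in $\Der\s$ of the stabilizer of $\chi$
centralizes $X$.

\begin{proposition}\label{classical}
If $\s$ is classical, every $p$-nilpotent element of $\bar\h$ acts trivially on
$\s$.
\end{proposition}

\begin{proof}
Here $\Der\s$ is the Lie algebra of the adjoint group. It equals $\s+\ft$, where
$\ft$ is the Lie algebra of a maximal torus, and no root vanishes on
$\ft\cap\s$. So every coset of $\s$ contains an element with centralizer $\ft$.
Having no nonzero nilpotent element in the centralizer is an open condition.
\end{proof}

\begin{proposition}\label{melikian}
No $\s_i$ is a Melikian algebra.
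\end{proposition}

\begin{proof}
We recall the structure of such an algebra (\cite{Ku},
\cite[\S\S4.3, 7.1]{St2}). Let $O=O(2;(n_1,n_2))$ be the divided power algebra.
It is a truncated algebra in $N=n_1+n_2$ variables. Let
$W=O\partial_1+O\partial_2$, and let $W_p$ be its $p$-closure in $\Der O$. Then
$\s=O\oplus W\oplus\tilde W$ is a $W_p$-equivariant free $O$-module of rank $5$,
and the bracket $\tilde W\times\tilde W\to O$ is the determinant. The invariant
form is the top coefficient of the product on $O\times O$ and of the
determinant on $W\times\tilde W$. Finally $\Der\s=\s+W_p$ is the $p$-closure of
$\s$, and $\s$ has codimension $N-2$ in it.

Suppose $\s$ occurs. Then $\Der\s$ is a direct factor of $\bar\g$. Let $\g_1$
and $\g_2$ be the inverse images of this factor and of the complementary one.
They commute, because $\s$ is perfect and generates $\Der\s$ under the $p$-map.
So $M(\g)\leq M(\g_1)M(\g_2)$ and $d(\g)=d(\g_1)+d(\g_2)$, and minimality gives
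$\g=\g_1$.

Put $Y=\partial_1+x_1^{(p^{n_1}-1)}\partial_2$. The fields $Y^{p^j}$,
$0\leq j<N$, span the tangent space of $O$. Each coset of $\s$ meets $W_p$.
Adding a general multiple of $Y$, we find $X'\in W_p$ in that coset with the
same spanning property. The centralizer $\s^{X'}$ then injects into $\s/\m\s$.
If it has dimension $5$, it contains an $O$-basis of $\tilde W$ and is not
abelian. But a coadjoint stabilizer of minimal dimension is abelian \cite{DV};
the argument, which differentiates the rank condition, holds in any
characteristic. So for general $X$ in the coset we have $\dim\s^X<5$. This
dimension is odd, hence at most $3$.

The centralizer of a general $X$ in $\Der\s$ thus has dimension at most $N+1$,
and the $p$-powers of $X$ span a subspace of dimension at least $N$ in it. So
this centralizer is abelian, and its $p$-map has at most one nilpotent Jordan
block of size greater than $1$. The same holds for its restricted subalgebra
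$\bar\h$. By Corollary \ref{codim}, $\g$ satisfies (KW), a contradiction.
\end{proof}

\subsection{Algebras of Cartan type}

Let $\s$ be of Cartan type. We recall its description, and that of
$\fd=\Der\s$, from \cite{Sk1} and \cite[Ch.~4, Ch.~6, \S7.1]{St2}. Let
$O=O(m;\underline n)$ be the divided power algebra, which is a truncated algebra
in $\sum n_i$ variables. Let $W=\sum O\partial_i$ and
$W_p=W+\sum k\partial_i^{p^j}$. Then $\s$ is the last term of the derived series
of a subalgebra $\fx\subset W$. This subalgebra is $W$ itself, or the
annihilator of a volume form or a Hamiltonian form, or the stabilizer of the
contact distribution. The forms have coefficients in $O\exp(x)$, where $x$ is a
linear combination of the $x_i^{(p^{n_i})}$. The algebra $O$ has no proper
nonzero $\s$-stable ideal. The algebra $\fd$ consists of the elements of $W_p$
which preserve the structure, a form being allowed to change by a constant
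factor. In particular $[\fd,\fd]\subset\fx$.

We need the following consequences.
\begin{itemize}
\item[(a)] In type $S$, the algebra $\fx$ is the kernel of the divergence
$W\to O$. This map is $\fd$-equivariant, and its cokernel has dimension at most
$1$. Moreover $\fd$ acts on $\fx/\s$ by scalars.
\item[(b)] In types $W$, $H$, $K$ there is a $\fd$-equivariant map
$\theta:E\to\fx$, where $E$ is $W$ or a free equivariant $O$-module of rank one.
The algebra $\s$ has codimension at most $1$ in $\theta(E)$, and $\fd$ acts on
$\fx/\theta(E)$ by scalars. The kernel of $\theta$ is zero, or a line spanned by
a generator of $E$.
\end{itemize}
In types $H$ and $K$, the map $\theta$ sends a Hamiltonian to its vector field.
The quotients $\fx/\s$ in (a) and $\fx/\theta(E)$ in (b) are zero, or are de
Rham cohomology groups twisted by a character; $W_p$ acts trivially on de Rham
cohomology.

We return to the generic stabilizer. Write $\bar\h=\ft\oplus\fu$, with $\ft$ a
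torus and $\fu$ $p$-nilpotent. By Corollary \ref{codim}, $\fu^{[p]}\neq0$. Let
$j\geq1$ be the largest integer such that $\fu_j=\fu^{[p]^j}$ is nonzero. Every
$w\in\fu_j$ satisfies $w^{[p]}=0$, and $w=y^{[p]}$ for some $y\in\fu$. In the
next statement scalars are extended to $\bar K$.

\begin{proposition}\label{cartan}
Let $\s=\s_i$ be of Cartan type. For $w$ in a dense open subset of $\fu_j$,
acting on $\fd=\Der\s$, one has
\begin{equation}\label{jordan}
\ker w\cap w^2\fd\subset w^{p-2}\s.
\end{equation}
\end{proposition}

\begin{proof}
We use the same letters for images in $\fd\subset\Der O$. As before, ``free''
for a $w$-module refers to $k[w]/(w^p)$. Both sides of \eqref{jordan} are sums
of $\ft$-weight spaces. We first show that, for general $w$, every weight
$\alpha$ satisfies one of the following:
\begin{itemize}
\item[(i)] $w^2\fd_\alpha=0$;
\item[(ii)] $O_\alpha$, $W_\alpha$ and, in case (b), $E_\alpha$ are free.
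\end{itemize}

\emph{Case 1: some element of $\fu_j$ is nonzero at the origin.} Then so is a
general $w$. As $w^p=0$, descent gives $x\in O$ with $w(x)=1$. The relation
$[w,x]=1$ shows that $O$, $W$ and $E$ are free. So (ii) holds for all $\alpha$.

\emph{Case 2: all elements of $\fu_j$ vanish at the origin.} We use the diagonal
action of $\g$ on $O\otimes K^s$ and $\fd\otimes K^s$. It satisfies
$x(a^{[p]})=(\ad a)^{p-1}(xa)$ and preserves the image of $\h\otimes_KK^s$. The
space $\ft+\fu_j$ is spanned by the elements $\zeta=(df)^{[p]^j}$, $f\in S^\g$,
and these are $\g$-invariant. The torus $\ft$ is defined over $K$, and splits
over $K^s$. Its toral elements are $\g$-invariant too, because $\h$ is abelian.

By Proposition \ref{free}, the submodules $O\ft$ and $O(\ft+\fu_j)$ are direct
summands of $\Der O$. They have the same fibre at the origin, so they coincide.
Choose toral elements $t_1,\dots,t_r$ which form an $O$-basis of $O\ft$. Any
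toral $t=\sum a_lt_l$ in $\ft$ has $\ft$-invariant coefficients, so
$t=t^p=\sum a_l^pt_l$. Hence the $t_l$ span $\ft$, and the weights are vectors
$\alpha\in\mathbb F_p^r$. By descent each $O_\alpha$ contains a unit.

Every $\zeta\in\ft+\fu_j$ has the form $\sum b_lt_l$ with $b_l\in O^\ft$. Put
$b_\alpha(\zeta)=\sum\alpha_lb_l$. For the invariant elements $\zeta$ above,
this function is $\g$-invariant. By Proposition \ref{free} its differential
along $O$ is either zero, or nonzero at the origin. It follows that for general
$w\in\fu_j$ each function $b_\alpha=b_\alpha(w)\in\m$ is either zero, or lies
outside $\m^2$.

For $v\in(\Der O)_\alpha$ we have
\[
[w,v]=b_\alpha v-\sum v(b_l)t_l .
\]
The last term defines an operator which takes values in $O\ft$ and kills
$O\ft$. So if $b_\alpha=0$, then $w^2$ kills $(\Der O)_\alpha$, and (i) holds.

Suppose $b_\alpha\notin\m^2$. Then every free $O$-module is free over
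$\bar K[b_\alpha]/(b_\alpha^p)$, and so are its weight spaces if it is
equivariant. The modules $O$, $W\cap O\ft$ and $W/(W\cap O\ft)$ are free over
$O$, by Proposition \ref{free}. On their parts of weight $\alpha$, the element
$w$ acts by $b_\alpha$. Thus $O_\alpha$ and $W_\alpha$ are free. If $E$ has rank
one, choose a $\ft$-invariant generator $e$, and write $we=ae$ with
$a\in O^\ft$. Since $w^2$ kills $\theta(e)\in\fd_0$ and $\dim\ker\theta\leq1$, we
have $a^3=0$. As $p\geq5$, this forces $a\in\m^2$. So $w$ acts on $E_\alpha$ by
$a+b_\alpha\notin\m^2$, and $E_\alpha$ is free. This proves (ii).

\smallskip
It remains to prove \eqref{jordan} in a weight satisfying (ii). Let
$u\in w^2\fd_\alpha$ with $wu=0$. Note that $u\in w\fx_\alpha$.

In case (a), $\fx_\alpha$ is the kernel of a map between free modules whose
cokernel has dimension at most $1$. Its Jordan blocks therefore have size $1$
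or $p$. Hence $u\in w^{p-1}\fx\subset w^{p-2}\s$.

In case (b), $u=\theta(e)$ with $e\in E_\alpha$ and $we\in\ker\theta$. Nilpotent
elements of $\fd$ map $\theta(E)$ into $\s$. If $we=0$, then $e\in w^{p-1}E$ and
$u\in w^{p-2}\s$. Otherwise $e_0=we$ spans $\ker\theta$ and generates $E$. This
cannot happen in Case 2, where $w$ would then kill $E_\alpha=O^\ft e_0$. In
Case 1 write $w=y^{[p]}$. Since $E$ is free for $w$, all Jordan blocks of $y$ on
$E$ have size $p^2$. Since $ye_0=0$, we get $e_0=w^{p-1}ye'$ for some $e'\in E$.
Then $e-w^{p-2}ye'$ is killed by $w$, and $\theta(ye')\in\s$. So again
$u\in w^{p-2}\s$.
\end{proof}

\subsection{Main results}

\begin{theorem}[First Kac--Weisfeiler conjecture]\label{main}
Let $\g$ be a finite dimensional restricted Lie algebra over an algebraically
closed field of characteristic $p>0$. The largest dimension of a simple
$\g$-module is $p^{(\dim\g-\ind\g)/2}$.
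\end{theorem}

\begin{proof}
Otherwise there is a minimal counterexample $\g$, and $p\geq5$ by Corollary
\ref{odd}. By Corollary \ref{radical} and Propositions \ref{sugawara},
\ref{local} and \ref{melikian}, it satisfies \eqref{socle} with each $\s_i$
classical or of Cartan type. Take a general $w\in\fu_j$. By Propositions
\ref{classical} and \ref{cartan}, the inclusion \eqref{jordan} holds for every
$\s_i$. Hence
\[
\ker w\cap w^2\bar\g\subset w^{p-2}\bar\g,
\]
so $w$ has no Jordan block on $\bar\g$ of size between $3$ and $p-2$. The same
is true on $\g$, since the $w$-invariant form $\eta$ splits off the centre.
This contradicts Corollary \ref{odd}.
\end{proof}

Over a dense open subset of $\operatorname{Spec}Z_p$, the centre $Z$ is locally
free and $U$ is an Azumaya algebra over it. This gives the generic structure of
the reduced enveloping algebras $U_\chi=U/(\xi(x)-\chi(x)^p:x\in\g)$.

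\begin{corollary}
For $\chi$ in a dense open subset of $\g^*$, the algebra $U_\chi$ is a matrix
algebra of size $p^{(\dim\g-\ind\g)/2}$ over a commutative algebra of dimension
$p^{\ind\g}$.
\end{corollary}

Finally, Proposition \ref{symbol} shows that $S^\g/\gr Z$ is a finitely
generated torsion module over the algebra of $p$-th powers.

\begin{corollary}[Numerical Duflo theorem]
The algebras $U(\g)^\g$ and $S(\g)^\g$ both have rank $p^{\ind\g}$, over $Z_p$
and $\gr Z_p$ respectively. There is a nonzero $a\in S(\g)$ such that
\[
a^p\,S(\g)^\g\subset\gr\big(U(\g)^\g\big)\subset S(\g)^\g .
\]
\end{corollary}

\begin{thebibliography}{MST}

\bibitem[AF]{AF} G. Almkvist, R. Fossum, \emph{Decomposition of exterior and
symmetric powers of indecomposable $\mathbb Z/p\mathbb Z$-modules in
characteristic $p$ and relations to invariants}, Lecture Notes in Math. 641,
Springer, 1978, 1--111.

\bibitem[AS]{AS} M. Andler, S. Sahi, \emph{Equivariant cohomology and tensor
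categories}, arXiv preprint, February 2008.

\bibitem[BK]{BK} R. Bezrukavnikov, D. Kaledin, \emph{Fedosov quantization in
positive characteristic}, J. Amer. Math. Soc. 21 (2008), 409--438.

\bibitem[Bl]{Bl} R. Block, \emph{Determination of the differentiably simple
rings with a minimal ideal}, Ann. of Math. 90 (1969), 433--459.

\bibitem[Di]{Di} J. Dixmier, \emph{Enveloping algebras}, Amer. Math. Soc., 1996.

\bibitem[Du]{Du} M. Duflo, \emph{Op\'erateurs diff\'erentiels bi-invariants sur
un groupe de Lie}, Ann. Sci. \'Ecole Norm. Sup. 10 (1977), 265--288.

\bibitem[DS]{DS} M. Duflo, V. Serganova, \emph{On associated variety for Lie
superalgebras}, arXiv preprint, 2005.

\bibitem[DV]{DV} M. Duflo, M. Vergne, \emph{Une propri\'et\'e de la
repr\'esentation coadjointe d'une alg\`ebre de Lie}, C. R. Acad. Sci. Paris 268
(1969), 583--585.

\bibitem[FP]{FP} E. Friedlander, B. Parshall, \emph{Rational actions associated
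to the adjoint representation}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987),
215--226.

\bibitem[GKO]{GKO} P. Goddard, A. Kent, D. Olive, \emph{Virasoro algebras and
coset space models}, Phys. Lett. B 152 (1985), 88--92.

\bibitem[Ka]{Ka} A. Kannan, \emph{New constructions of exceptional simple Lie
superalgebras with integer Cartan matrix in characteristics 3 and 5 via tensor
categories}, Transform. Groups (2022).

\bibitem[Ku]{Ku} M. Kuznetsov, \emph{The Melikyan algebras as Lie algebras of
the type $G_2$}, Comm. Algebra 19 (1991), 1281--1312.

\bibitem[Ma]{Ma} C. Ma, \emph{Reduced enveloping algebras and the index of the
restricted Melikian algebra}, arXiv:2612.02248.

\bibitem[MP]{MP} C. Ma, A. Premet, \emph{The Harish-Chandra centre and the
Azumaya locus of the second Witt--Jacobson Lie algebra}, arXiv:2611.41193.

\bibitem[MST]{MST} B. Martin, D. Stewart, L. Topley, \emph{A proof of the first
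Kac--Weisfeiler conjecture in large characteristics}, with an appendix by
A. Tikaradze, Represent. Theory 23 (2019), 278--293.

\bibitem[Mi]{Mi} A. Mil'ner, \emph{Maximal degree of irreducible Lie algebra
representations over a field of positive characteristic}, Funct. Anal. Appl. 14
(1980), 136--137.

\bibitem[Os]{Os} V. Ostrik, \emph{On symmetric fusion categories in positive
characteristic}, Selecta Math. 26 (2020).

\bibitem[Pr]{Pr} A. Premet, \emph{Complexity of Lie algebra representations and
nilpotent elements of the stabilizers of linear forms}, Math. Z. 228 (1998),
255--282.

\bibitem[PS]{PS} A. Premet, S. Skryabin, \emph{Representations of restricted
Lie algebras and families of associative $\mathcal L$-algebras}, J. Reine Angew.
Math. 507 (1999), 189--218.

\bibitem[PSt]{PSt} A. Premet, H. Strade, \emph{Simple Lie algebras of small
characteristic VI. Completion of the classification}, J. Algebra 320 (2008),
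3559--3604.

\bibitem[Sk1]{Sk1} S. Skryabin, \emph{Modular Lie algebras of Cartan type over
algebraically non-closed fields I}, Comm. Algebra 19 (1991), 1629--1741.

\bibitem[Sk2]{Sk2} S. Skryabin, \emph{Representations of the Poisson algebra in
prime characteristic}, Math. Z. 243 (2003), 563--597.

\bibitem[St1]{St1} H. Strade, \emph{Darstellungen aufl\"osbarer
Lie-$p$-Algebren}, Math. Ann. 232 (1978), 15--32.

\bibitem[St2]{St2} H. Strade, \emph{Simple Lie algebras over fields of positive
characteristic I. Structure theory}, de Gruyter, 2004.

\bibitem[To]{To} L. Topley, \emph{A non-restricted counterexample to the first
Kac--Weisfeiler conjecture}, Proc. Amer. Math. Soc. 145 (2017), 1937--1942.

\bibitem[WK]{WK} B. Weisfeiler, V. Kac, \emph{Irreducible representations of
Lie $p$-algebras}, Funct. Anal. Appl. 5 (1971), 111--117.

\bibitem[Yu]{Yu} S. Yuan, \emph{Inseparable Galois theory of exponent one},
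Trans. Amer. Math. Soc. 149 (1970), 163--170.

\bibitem[Za]{Za} H. Zassenhaus, \emph{The representations of Lie algebras of
prime characteristic}, Proc. Glasgow Math. Assoc. 2 (1954), 1--36.

\end{thebibliography}
\end{document}
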